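\documentclass{article}

\usepackage{indentfirst}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\def\co{\colon\thinspace}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sF}{\mathsf F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Fibered knots and the homotopy types of symplectic $4$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X_K$ be the result of Fintushel--Stern knot surgery on a homologically essential fiber of a torus bundle. We prove that if the knot $K$ is not fibered, then no symplectic $4$--manifold is homotopy equivalent to $X_K$. We also prove that a closed aspherical $3$--manifold $N$ fibers over the circle whenever $S^1\times N$ is homotopy equivalent to a symplectic $4$--manifold. Thus the fibering theorems of Ni and of Friedl--Vidussi for these manifolds hold for every smooth structure. The proof uses instantons to bound the first Betti numbers of finite covers.
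\end{abstract}

\section{Introduction}

Whether a closed $4$--manifold is symplectic usually depends on its smooth structure. For example, the knot surgery of Fintushel and Stern \cite{FS} produces many manifolds homeomorphic to the K3 surface. They are symplectic when the knot is fibered, and by the work of Taubes \cite{T1,T2} they are not symplectic when its Alexander polynomial is not monic. Obstructions which apply to all smooth structures at once are much scarcer.

There are two notable families for which being symplectic is known to be equivalent to a fibering condition. Friedl and Vidussi \cite{FV1} showed that $S^1\times N$ is symplectic exactly when the $3$--manifold $N$ fibers over the circle. Ni \cite{Ni} showed that knot surgery on an essential fiber of a torus bundle gives a symplectic manifold exactly when the knot is fibered. Both proofs compute the Seiberg--Witten invariants of finite covers from the Meng--Taubes theorem \cite{MT}. This requires a smoothly embedded product piece, so the proofs say nothing about other smooth structures on the same manifolds.

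Our main results show that in both families the obstruction belongs to the homotopy type.

\begin{thm}\label{thm:Knot}
Let $X$ be a torus bundle over a closed surface, with fiber $T$ nonzero in $H_2(X;\R)$. Let $X_K$ be obtained by knot surgery on $T$ using a knot $K\subset S^3$. Then $X_K$ is homotopy equivalent to a closed symplectic $4$--manifold if and only if $K$ is fibered.
\end{thm}

\begin{thm}\label{thm:Product}
Let $N$ be a closed aspherical $3$--manifold. Then $S^1\times N$ is homotopy equivalent to a closed symplectic $4$--manifold $(Y,\omega)$ if and only if $N$ fibers over $S^1$. Moreover, if $[\omega]$ is rational, then its K\"unneth component in $H^1(N;\Q)$ is a fibered class.
\end{thm}

The manifold $X_K$ has the cohomology ring and the characteristic numbers of the symplectic manifold $X$, so Theorem~\ref{thm:Knot} cannot be seen from these. The two theorems can also be read as restrictions on fundamental groups.

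\begin{cor}\label{cor:Group}
Let $M$ be either $X_K$ with $K$ not fibered, or $S^1\times N$ with $N$ aspherical and not fibered. No closed symplectic $4$--manifold has Euler characteristic zero and fundamental group $\pi_1(M)$.
\end{cor}

Ni's theorem is one case of a conjecture about all genus one Lefschetz fibrations \cite[Conjecture~1.1]{Ni}. We do not settle the case with singular fibers. The example of the K3 surface shows that Theorem~\ref{thm:Knot} has no analogue there.

As in \cite{Ni}, we pass to finite covers and use the vanishing theorem for twisted Alexander polynomials of Friedl and Vidussi \cite{FV2}. We use it to construct covers with large first Betti number. The computation of Seiberg--Witten invariants is replaced by the following inequality. Call a class in $H_2(Y;\Z)$ {\it toral} if some nonzero multiple of it is a sum of classes represented by continuous maps $T^2\to Y$. We write $K_\omega$ for the canonical class.

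\begin{thm}\label{thm:Betti}
Let $(Y,\omega)$ be a closed minimal symplectic $4$--manifold with $\chi(Y)=\sigma(Y)=0$ and $b_2^+(Y)>1$. If $[\omega]$ takes integer values on all toral classes, then
\[b_1(Y)\le 6\,K_\omega\cdot[\omega]+14.\]
\end{thm}

When $K_\omega$ is torsion, Bauer \cite{B} and Li \cite{L} proved the sharp bound $b_1\le4$. The product of a torus of area one with a surface of genus at least two has $b_1=K_\omega\cdot[\omega]+4$, so a linear bound is the best one can expect.

To prove Theorem~\ref{thm:Betti} we count pairs consisting of an instanton and a harmonic spinor, as in the spin polynomial invariants of Pidstrigach and Tyurin \cite{PT1}. Our bundle is modelled on the extensions which Friedman \cite{Fr} used on elliptic surfaces. We show that the count is odd by means of the non-abelian monopole cobordism, due to Pidstrigach--Tyurin \cite{PT2} and Okonek--Teleman \cite{OT} and developed by Feehan--Leness \cite{FL}. In general this cobordism requires gluing theory at reducibles in the lower Uhlenbeck levels. We remove those reducibles by a perturbation which depends on their Spin$^c$ structure, so no gluing is needed.

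We then show that the count is even when $b_1$ is large, using the action of flat line bundles on instantons. Ruberman and Saveliev \cite{RS} used the action of line bundles of order two to study the parity of instanton counts on homology tori.

All manifolds below are smooth and oriented, and closed manifolds and their covers are connected. The letter $C$ denotes constants which may change from line to line.

Section~\ref{sect:Alex} recalls the vanishing theorem. Section~\ref{sect:SW} extracts what we need from the work of Taubes. Section~\ref{sect:Count} shows that our count is odd, and Section~\ref{sect:Picard} deduces Theorem~\ref{thm:Betti}. The covering spaces are constructed in Section~\ref{sect:Cover}, and the main theorems are proved in Section~\ref{sect:Proof}.

\section{Twisted Alexander polynomials}\label{sect:Alex}

Let $N$ be a closed $3$--manifold and $\phi\in H^1(N;\Z)$ a nonzero class. We say that $\phi$ is {\it fibered} if it is induced by a fibration over $S^1$. By Stallings' theorem, for irreducible $N$ this holds if and only if the kernel of $\phi\co\pi_1(N)\to\Z$ is finitely generated. In particular, a non-fibered class remains non-fibered in finite covers. A rational class is called fibered if an integral multiple of it is.

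Let $\alpha\co\pi_1(N)\to G$ be an epimorphism onto a finite group, and let $\widetilde N$ be the corresponding cover. The twisted Alexander polynomial $\Delta^\alpha_{N,\phi}$ is the order of the module $H_1(\widetilde N;\Z[t^{\pm1}])$, where the coefficients are twisted by the pull-back of $\phi$. It vanishes exactly when this module has positive rank.

\begin{thm}[Friedl--Vidussi \cite{FV2}]\label{thm:FV}
If $\phi$ is not fibered, then $\Delta^\alpha_{N,\phi}=0$ for some epimorphism $\alpha$ onto a finite group.
\end{thm}

\begin{cor}\label{cor:Cyclic}
If $\phi$ is not fibered, then $N$ has a finite regular cover $\widetilde N$ with the following property. For every sufficiently large prime $l$, the pull-back of $\phi$ modulo $l$ determines an $l$--fold cyclic cover $\widetilde N_l\to\widetilde N$, and $b_1(\widetilde N_l)\ge l$.
\end{cor}
\begin{proof}
Take $\widetilde N$ from Theorem~\ref{thm:FV}. Write the pull-back of $\phi$ as $d\phi_0$ with $\phi_0$ primitive, and let $\widetilde N_\infty$ be the infinite cyclic cover given by $\phi_0$. Then $H_1(\widetilde N_\infty;\Q)$ has a free $\Q[t^{\pm1}]$--summand. If $l\nmid d$, the Wang sequence shows that $H_1(\widetilde N_\infty;\Q)/(t^l-1)$ injects into $H_1(\widetilde N_l;\Q)$.
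\end{proof}

\section{Symplectic geometry and the Seiberg--Witten equations}\label{sect:SW}

In Sections~\ref{sect:SW}--\ref{sect:Picard}, $(Y,\omega)$ is as in Theorem~\ref{thm:Betti} and $b=b_1(Y)$. Note that $K_\omega^2=2\chi+3\sigma=0$. Put $H(Y)=H^2(Y;\Z)/\mathrm{Tors}$, which we identify with $H_2(Y;\Z)/\mathrm{Tors}$. The image of $E\in H^2(Y;\Z)$ in $H(Y)$ is denoted by $\overline E$.

Given a metric, let $S^\pm$ be the spinor bundles of the canonical Spin$^c$ structure, with a fixed Spin$^c$ connection. Thus $c_1(S^+)=-K_\omega$. Let $\mathfrak h\cong i\Lambda^+$ be the bundle of trace-free Hermitian endomorphisms of $S^+$. For a unitary connection $A$ on a bundle $V$, let $\cD_A$ be the Dirac operator on $S^+\otimes V$, and let $\sF_A$ be the section of $\mathfrak h\otimes\mathrm{Herm}(V)$ given by Clifford multiplication by $F_A^+$. Then
\begin{equation}\label{eq:Weitz}
\cD_A^*\cD_A=\nabla_A^*\nabla_A+\mathsf R+\sF_A,
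\end{equation}
where $\mathsf R$ does not depend on $A$.

For $\Phi\in S^+\otimes V$, let $\mu(\Phi)$ be the component of $\Phi\Phi^*$ in $\mathfrak h\otimes\mathrm{Herm}(V)$. A subscript $0$ denotes the part which is trace-free on $V$. When $V$ has rank two, diagonalizing $\Phi$ gives
\begin{equation}\label{eq:Proper}
\langle\mu(\Phi)_0\Phi,\Phi\rangle\ge\tfrac14|\Phi|^4.
\end{equation}

Let $L$ be a line bundle with $c_1(L)=E$, and let $\eta\in\Gamma(\mathfrak h)$. We write $M(E,\eta)$ for the moduli space of solutions on $L$ of the Seiberg--Witten equations
\[\cD_a\Psi=0,\qquad \sF_a=\mu(\Psi)+\eta.\]
Its expected dimension is $E^2-K_\omega\cdot E$. Charge conjugation identifies it with $M(K_\omega-E,\eta')$, for a perturbation $\eta'$ depending only on $\eta$.The harmonic part of $\eta$ is denoted by $[\eta]$. We regard it as an element of the self-dual subspace $H^+\subset H^2(Y;\R)$, normalized so that $[\sF_a]$ is the self-dual projection $E^+$ of $E$.

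Let $J$ be an $\omega$--compatible almost complex structure. A class in $H^2(Y;\Z)$ is {\it effective} if it is dual to a sum, possibly empty, of simple $J$--holomorphic curves with positive multiplicities.

\begin{thm}[Taubes \cite{T1,T2,T3}]\label{thm:Taubes}
The Seiberg--Witten invariants of $E=0$ and of $E=K_\omega$ are $\pm1$. For the metric determined by $\omega$ and $J$, there is a family of perturbations $\eta^r$, $r>0$, such that if $E$ is not effective, then $M(E,\eta^r)$ is empty for all large $r$.
\end{thm}

We will need moduli spaces which are actually empty, rather than ones with vanishing invariants. This can be arranged if the perturbation is allowed to depend on the class.

\begin{lem}\label{lem:SW}
There exist a set $\mathcal E\subset H(Y)$ containing $0$ and $\overline K_\omega$, a metric, and perturbations $\eta_e$ for $e\in H(Y)$, only finitely many of which are distinct, with the following properties.
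\begin{enumerate}
\item Every $e\in\mathcal E$ is toral, and $[\omega]\cdot e>0$ unless $e=0$. Also $e\cdot e'=0$ for all $e,e'\in\mathcal E$.
\item We have $\xi^+\ne0$ for every nonzero $\xi\in H(Y)$, and $2[\eta_e]\notin\xi_1^++\R\xi_2^+$ for all $e,\xi_1,\xi_2\in H(Y)$.
\item If $M(E,\eta_{\overline E})$ is nonempty, then either $E=0$ or $\overline E\in\mathcal E\setminus\{0\}$. The space $M(0,\eta_0)$ consists of an odd number of points, all irreducible and regular.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $J$ generic. Let $\mathcal E$ be the set of $e$ such that both $e$ and $\overline K_\omega-e$ have effective lifts. It contains $0$ and $\overline K_\omega$ by Theorem~\ref{thm:Taubes}.

A simple curve $\Sigma$ with domain of genus $g$ has nonnegative index, so $-K_\omega\cdot\Sigma\ge1-g$. The adjunction formula then gives $\Sigma^2\ge g-1$. If $\Sigma^2=-1$, then $\Sigma$ is an exceptional sphere, which is excluded by minimality. So any two effective classes pair nonnegatively.

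For $e\in\mathcal E$, the cycles representing $e$ and $\overline K_\omega-e$ add up to a cycle of square zero. Hence each of their components $\Sigma$ has $\Sigma^2=K_\omega\cdot\Sigma=0$, and so $g\le1$. Thus $e$ is toral and $e\cdot K_\omega=0$. If also $e'\in\mathcal E$, then $0\le e\cdot e'\le e\cdot K_\omega=0$. This proves (1).

Start with the metric determined by $J$. For metrics near it and small perturbations, the usual a priori bounds show that only a fixed finite set of classes of nonnegative expected dimension can have solutions. Let $\mathcal F\subset H(Y)$ be the image of this set, together with $0$.

If $e\in\mathcal F\setminus\mathcal E$, then either no lift of $e$ is effective or no lift of $\overline K_\omega-e$ is effective. By Theorem~\ref{thm:Taubes} and charge conjugation, we can choose $\eta_e$ so that $M(E,\eta_e)$ is empty for each of the finitely many lifts $E$ of $e$. A nonzero torsion class is not effective, so we can choose $\eta_0$ with $M(E,\eta_0)$ empty for all nonzero torsion $E$. For all other $e$, use one small perturbation.

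Emptiness of these finitely many moduli spaces is an open condition. We may therefore perturb the metric so that $\xi^+\ne0$ for all $\xi\ne0$ \cite[Section~4.3]{DK}, and then make the perturbations generic. The moduli spaces of negative expected dimension become empty, which gives (3). The rest of (2) holds generically, because countably many lines cannot fill an open subset of $H^+$ when $b_2^+>1$.
\end{proof}

We fix this metric and these perturbations from now on.

\begin{lem}\label{lem:D}
There is a class $D\in H^2(Y;\Z)$ with the following properties. The class $\overline D$ is primitive, $D\cdot e>0$ for all nonzero $e\in\mathcal E$, and the integer $\delta=K_\omega\cdot D+2$ satisfies
\[D^2=-\delta,\qquad 2\le\delta\le K_\omega\cdot[\omega]+2.\]
\end{lem}
\begin{proof}
Let $I\subset H(Y)$ be the saturation of the span of $\mathcal E$. It is isotropic and consists of toral classes.

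If $I\neq0$, then $[\omega]$ maps $I$ onto $d\Z$ for some integer $d\ge1$. By unimodularity there is a class $D$ which agrees with $[\omega]/d$ on $I$, and there is $Q\in I$ with $D\cdot Q=1$. If $I=0$, take any primitive isotropic class $Q$, which exists since $\sigma=0$, and any $D$ with $D\cdot Q=1$.

In both cases, adding $Q$ to $D$ changes neither $D\cdot Q$ nor the restriction of $D$ to $I$. It increases the even integer $D^2+K_\omega\cdot D$ by $2$. So we can make this integer equal to $-2$.
\end{proof}

\section{Instantons and harmonic spinors}\label{sect:Count}

For $k\ge0$, let $V_k$ be the Hermitian bundle of rank two with $c_1=D$ and $c_2=-k$. Fix a connection $\vartheta$ on its determinant line bundle, and fix $p>4$. We consider $L^p_1$ unitary connections $A$ on $V_k$ whose determinant has the same curvature as $\vartheta$, modulo the full unitary gauge group of class $L^p_2$. Comparing the determinant with $\vartheta$ gives a gauge invariant point
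\[\det A\in\cJ=H^1(Y;\R)/H^1(Y;\Z).\]
We call $A$ {\it reducible} if it preserves a line subbundle.

We use holonomy perturbations, following Kronheimer \cite{Kr}. A {\it family of loops} over a ball $B\subset Y$ is a smooth map $\gamma\co[0,1]\times B\to Y$ such that $\gamma(0,x)=\gamma(1,x)=x$ and each $\gamma(s,\cdot)$ is an embedding. Its holonomy is a continuous automorphism of $V_k|_B$.

Choose countably many triples $\alpha=(\gamma_0,\gamma_1,\gamma_2)$ of families, each triple over a common ball $B_\alpha$. We require that at each point of $Y$ they give a $C^1$--dense set of triples of based loops, and that those with $\gamma_0$ constant give a dense set of pairs. If $h_0,h_1,h_2$ are the three holonomies, put
\[R_\alpha(A)=h_0\,(h_1h_2h_1^{-1}h_2^{-1}-1).\]

Let $\mathcal P$ be the Banach space of sequences $\mathfrak p=(u_\alpha,v_\alpha)$, where $u_\alpha$ and $v_\alpha$ are continuous sections of $\mathfrak h\otimes\C$ and $\mathrm{Hom}(S^+,S^-)$ vanishing outside $B_\alpha$. Its norm is $\sum e^{l_\alpha}(\sup|u_\alpha|+\sup|v_\alpha|)$, where $l_\alpha$ bounds the lengths of the loops in $\alpha$. Define
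\[\mathsf p(A)=\Big(\text{Hermitian part of }\sum u_\alpha\otimes R_\alpha(A)\Big)_0,\qquad
\mathsf q(A)=\sum v_\alpha\otimes R_\alpha(A).\]
We always assume $\|\mathfrak p\|<1$. These maps have the following properties.
\begin{enumerate}
\item[(P1)] They are uniformly bounded, and they are smooth as functions of a continuous connection. Since $L^p_1\subset C^0$ is compact, they contribute compact terms to linearized equations.
\item[(P2)] They vanish when $A$ is reducible.
\item[(P3)] If $A$ is irreducible, the $R_\alpha(A)$ span $\mathrm{End}(V_k)$ at every point.
\end{enumerate}
For (P3), note that some commutator $h$ of holonomies is a nontrivial element of $SU(2)$. Then $h-1$ is invertible, and the holonomies $h_0$ span all endomorphisms by Burnside's theorem.

Let $\mathcal N_k$ be the moduli space of pairs $(A,\Phi)$, where $\Phi$ is an $L^p_1$ section of $S^+\otimes V_k$, satisfying
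\begin{gather}
(\sF_A)_0=\mathsf p(A),\label{eq:ASD}\\
\cD_A\Phi+\mathsf q(A)\Phi=0,\qquad\|\Phi\|_{L^2}=1.\label{eq:Dirac}
\end{gather}
Every solution of (\ref{eq:ASD}) is irreducible. Indeed, suppose that $V_k=L\oplus L'$ is a parallel splitting. The class $\xi=c_1(L)-c_1(L')$ is nonzero in $H(Y)$, since $\overline D$ is primitive. By (P2) we would have $\xi^+=0$, contrary to Lemma~\ref{lem:SW}.

As $\chi=\sigma=0$, the instanton equation with fixed determinant has index $8c_2-2c_1^2=2\delta-8k$. The operator $\cD_A$ has complex index $\frac12(D^2-K_\omega\cdot D)+k=1-\delta+k$. The normalization of $\Phi$ and the scalar gauge transformations each remove one dimension. So the expected dimension of $\mathcal N_k$ is
\[b+(2\delta-8k)+2(1-\delta+k)-2=b-6k.\]

The goal of this section is the following proposition.

\begin{prop}\label{prop:Odd}
For $\mathfrak p$ in a residual subset of the unit ball of $\mathcal P$, each $\mathcal N_k$ is a smooth manifold of dimension $b-6k$, and $0$ is a regular value of $\det\co\mathcal N_k\to\cJ$. For $k=0$, its preimage consists of an odd number of points.
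\end{prop}

We prove it by deforming (\ref{eq:ASD}) to a non-abelian monopole equation. The deformation includes a term which equals the perturbation of Lemma~\ref{lem:SW} at each reducible. To define it, fix a small $\epsilon>0$, to be chosen in Lemma~\ref{lem:Red}. Let $\varrho\in\mathrm{Herm}_0(V_k)$ be the trace-free part of the trace of $\Phi\Phi^*$ over $S^+$, and put
\[\Theta=\frac{(1+\epsilon^{-1}\nabla_A^*\nabla_A)^{-1}\varrho}{(1+\epsilon^{-1}\Delta)^{-1}|\Phi|^2}.\]
The denominator is a positive function, and Kato's inequality gives $|\Theta|\le1$. Let $c=c(A,\Phi)\in H^2(Y;\R)$ be the sum of $\frac12D$ and the harmonic part of $\frac i{2\pi}\tr(\Theta F_A)$. If $L$ is a parallel line subbundle, with orthogonal projection $\Pi_L$, and $\Phi$ is a section of $S^+\otimes L$, then
\begin{equation}\label{eq:Theta}
\Theta=\Pi_L-\tfrac12,\qquad c=c_1(L).
\end{equation}

Choose a smooth function $\rho\co H^2(Y;\R)\to[0,1]$, equal to $1$ near $0$, whose translates by $H(Y)$ have disjoint supports. Define the bounded smooth map
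\[\eta(x)=\sum_{e\in H(Y)}\rho(x-e)\,(2\eta_e-\sF_\vartheta).\]
Finally, choose smooth functions $t(s)$ and $\tau(s)$ on $[0,\infty)$. We require that $t=0$ on $[0,1]$, that $t'>0$ on $(1,\infty)$, and that $t\to\infty$. We also require that $0\le\tau\le1$, that $\tau(0)=0$, and that $\tau=1$ on $[1,\infty)$. The deformed equation is
\begin{equation}\label{eq:Mono}
(\sF_A)_0=\mathsf p(A)+t(s)\,\mu(\Phi)_0+\tau(s)\,\eta(c)\otimes\Theta.
\end{equation}
At $s=0$ it is (\ref{eq:ASD}). The last term is smooth in $(A,\Phi)$, and its derivative is a compact operator into $L^p$.

Let $\mathcal W_k$ be the moduli space of triples $(s,A,\Phi)$ which satisfy (\ref{eq:Dirac}), (\ref{eq:Mono}) and $\det A=0$. Its expected dimension is $1-6k$.

\begin{lem}\label{lem:Bounds}
For all solutions of (\ref{eq:Dirac}) and (\ref{eq:Mono}), the quantities $t$, $k$, $\sup|\Phi|$, $\sup|\sF_A|$ and $\|F_A\|_{L^2}$ are bounded by a constant independent of $\epsilon$ and $\mathfrak p$.
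\end{lem}
\begin{proof}
Put $u=|\Phi|^2$. We have $|\cD_A\Phi|\le C|\Phi|$. Pairing (\ref{eq:Weitz}) with $f\Phi$ for test functions $f$ gives the distributional identity
\[\tfrac12\Delta u+|\nabla_A\Phi|^2+\langle(\mathsf R+\sF_A)\Phi,\Phi\rangle=|\cD_A\Phi|^2+d^*w,\]
where $w$ is a $1$--form with $|w|\le Cu$. By (\ref{eq:Proper}) and (\ref{eq:Mono}),
\[\langle\sF_A\Phi,\Phi\rangle\ge\tfrac t4u^2-Cu.\]
Integrating gives $t\int u^2\le C$. Since $\int u=1$, this bounds $t$.

We also obtain $(1+\Delta)u\le Cu+2d^*w$. The operator $(1+\Delta)^{-1}$ preserves positivity. Both it and $(1+\Delta)^{-1}d^*$ map $L^a$ to $L^{a'}$ when $1/a-1/a'<1/4$. Starting from $L^1$, five iterations bound $\sup u$.

Now (\ref{eq:Mono}) bounds $\sF_A$, and the Chern--Weil formula bounds $k$ and $\|F_A\|_{L^2}$.
\end{proof}

We use Uhlenbeck's compactness theorem in the following form; see \cite{U1,U2}, \cite[Section~4.4]{DK} and \cite{Kr}. Let $A_i$ be connections on $V_k$ as above, with $\sup|\sF_{A_i}|$ bounded. After passing to a subsequence, there are a finite set $Z\subset Y$, an integer $k'\ge k+|Z|$ and an $L^p_1$ connection $A$ on $V_{k'}$ with the following property. Under suitable bundle isomorphisms over $Y\setminus Z$, the $A_i$ converge to $A$ weakly in $L^p_1$ on compact subsets. We call $A$ an {\it Uhlenbeck limit}.

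\begin{lem}\label{lem:Compact}
Fix $\epsilon$, and suppose that $\mathfrak p_i\to\mathfrak p$. Any sequence of solutions of (\ref{eq:Dirac}) and (\ref{eq:Mono}) for $\mathfrak p_i$ has a subsequence whose Uhlenbeck limit is a solution for $\mathfrak p$, and $\det A_i\to\det A$. If $Z$ is empty, the convergence is strong in $L^p_1$. The same holds for solutions of (\ref{eq:ASD}) alone.
\end{lem}
\begin{proof}
Lemma~\ref{lem:Bounds}, or (P1) in the case of (\ref{eq:ASD}), lets us apply Uhlenbeck's theorem. The connections converge uniformly on compact subsets of $Y\setminus Z$, so their determinants converge in $\cJ$. In a family of loops, the base points of the loops which meet $Z$ form a set of measure zero. Hence $\mathsf p_i(A_i)$ and $\mathsf q_i(A_i)$ converge boundedly almost everywhere to $\mathsf p(A)$ and $\mathsf q(A)$.

The spinors are uniformly bounded, and by ellipticity a subsequence converges locally uniformly away from $Z$. So the limit $\Phi$ has norm one. Being bounded, it solves the Dirac equation across $Z$, and so it lies in $L^p_1$.

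The numerators of $\Theta_i$ are bounded in $L^\infty$, and their covariant derivatives are bounded in $L^2$. Any limit of them solves the defining equation away from $Z$. It then solves it on $Y$, because points have zero capacity. Thus $\Theta_i\to\Theta$ boundedly almost everywhere along a subsequence. Since $F_{A_i}$ is bounded in $L^2$ and converges weakly away from $Z$, we also have $c_i\to c$.

So the limit solves the equations. When $Z$ is empty, all the nonlinear terms converge in $L^p$, and elliptic estimates give strong convergence.
\end{proof}

We will use weak unique continuation: a solution of a Dirac equation with bounded potential which vanishes on a nonempty open set is zero \cite{BMW}.

\begin{lem}\label{lem:Red}
If $\epsilon$ is small enough, then for every $\mathfrak p$ the following holds. The spaces $\mathcal W_k$ with $k>0$ contain no reducible connections. The reducible points of $\mathcal W_0$ have $s>1$ and correspond bijectively to the points of $M(0,\eta_0)$.
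\end{lem}
\begin{proof}
Let $V_k=L\oplus L'$ be a parallel splitting for a solution, and write $\Phi=\Phi_1+\Phi_2$ accordingly. Recall that $\mathsf p(A)=\mathsf q(A)=0$.

By Lemma~\ref{lem:Bounds}, the nonzero class $\xi=c_1(L)-c_1(L')\in H(Y)$ lies in a fixed finite set. Moreover, modulo gauge, the induced connection on $\mathrm{Hom}(L',L)$ lies in a fixed bounded subset of $L^p_1$. A bundle with nonzero real Chern class has no parallel section. So by compactness, the first eigenvalue of $\nabla_A^*\nabla_A$ on $\mathrm{Hom}(L',L)$ has a positive lower bound. All these bounds are independent of $\epsilon$ and $\mathfrak p$.

For a bounded function $f$, the function $(1+\epsilon^{-1}\Delta)^{-1}f$ is uniformly within $C\epsilon\sup|f|$ of the mean of $f$. So the diagonal entries of $\Theta$ are within $C\epsilon$ of constants. The harmonic part of the diagonal component of (\ref{eq:Mono}) therefore gives
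\[\big|\xi^+-\lambda\,(2[\eta_e]-D^+)\big|\le C(t+\epsilon)\]
for some $\lambda\in\R$ and some $e$. There are finitely many possibilities for $\xi$ and $\eta_e$. By Lemma~\ref{lem:SW}(2), the left side has a positive lower bound. Hence there is $t_0>0$ such that $t\ge t_0$ whenever $\epsilon$ is small. In particular $s>1$ and $\tau=1$.

Next consider the off-diagonal component of (\ref{eq:Mono}). The off-diagonal entry of $\mu(\Phi)$ has norm at least $|\Phi_1||\Phi_2|/\sqrt2$, and that of $\varrho$ has norm at most $|\Phi_1||\Phi_2|$. The eigenvalue bound now gives
\[t_0\,\big\||\Phi_1||\Phi_2|\big\|_{L^2}\le C\epsilon\,\big\||\Phi_1||\Phi_2|\big\|_{L^2}.\]
For small $\epsilon$, this forces $|\Phi_1||\Phi_2|=0$. By unique continuation one of the two components vanishes, say $\Phi_2$.

Put $E=c_1(L)$, and let $a$ be the connection on $L$. By (\ref{eq:Theta}), the equations become
\[\cD_a\Phi=0,\qquad \sF_a=\tfrac t2\mu(\Phi)+\eta_{\overline E}.\]
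So $(a,\sqrt{t/2}\,\Phi)$ defines a point of $M(E,\eta_{\overline E})$. By Lemma~\ref{lem:SW}(3), either $E=0$ or $\overline E\in\mathcal E\setminus\{0\}$. In the second case $c_2(V_k)=E\cdot(D-E)=D\cdot E>0$, which is impossible. So $E=0$, and then $k=0$.

Conversely, a point $(a,\Psi)$ of $M(0,\eta_0)$ determines the connection on $L'$ by the condition $\det A=0$, and determines $s$ by $t(s)=2\|\Psi\|^2_{L^2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Odd}]
Fix $\epsilon$ as in Lemma~\ref{lem:Red}. The gauge group acts freely on pairs $(A,\Phi)$ with $A$ irreducible.

We claim that at such a solution the linearized equations are surjective, when $\mathfrak p$ and $\Phi$ are allowed to vary. Let $(\psi_0,\psi_1)$ annihilate the image, where $\psi_0$ is paired with the curvature equation and $\psi_1$ with the Dirac equation. Varying the $u_\alpha$ and using (P3) gives $\psi_0=0$. Varying the $v_\alpha$ shows that $\psi_1$ vanishes on the open set where $\Phi\ne0$. Varying $\Phi$ shows that $(\cD_A+\mathsf q(A))^*\psi_1=0$; the normalization causes no loss, since $\Phi$ itself lies in the kernel of $\cD_A+\mathsf q(A)$. By unique continuation $\psi_1=0$, which proves the claim.

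By the Sard--Smale theorem, for a residual set of $\mathfrak p$ the spaces $\mathcal N_k$, their fibers over $0\in\cJ$, and the irreducible parts of the $\mathcal W_k$ are all regular. Together with Lemma~\ref{lem:Red}, this shows that $\mathcal W_k$ is empty for $k>0$. By Lemma~\ref{lem:Compact}, $\mathcal W_0$ is compact. Away from its finitely many reducible points it is a $1$--manifold, whose boundary is the fiber of $\mathcal N_0$ over $0$.

Consider a reducible point. Its stabilizer is the circle of constant gauge transformations $\mathrm{diag}(1,z)$. On the fixed part of a slice, the equations are the Seiberg--Witten equations, by (P2) and (\ref{eq:Theta}). Their linearization is invertible, because $M(0,\eta_0)$ is regular and $t'(s)>0$. On the remaining part of the slice and of the target, the circle acts with weights $\pm1$.

The linearization on the whole slice has real index $2$, since the quotient has expected dimension $1$. So a Kuranishi model is a smooth map $f$ from a neighborhood of $0\in\C^{j+1}$ to $\C^j$, for some $j\ge0$, which is equivariant for scalar multiplication by $S^1$. Its zeros other than $0$ are irreducible solutions, so they are regular. On a generic small sphere, $f$ defines a transverse section of $\mathcal O(1)^{\oplus j}$ over $\C P^j$. Such a section has an odd number of zeros.

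Remove these small neighborhoods of the reducibles. What is left is a compact $1$--manifold, which has an even number of boundary points. Hence the fiber of $\mathcal N_0$ over $0$ has the same parity as $M(0,\eta_0)$, which is odd.
\end{proof}

\section{The action of flat line bundles}\label{sect:Picard}

The torus $\cJ$ acts on gauge classes of connections by tensor product with flat line bundles, and
\[\det(A\otimes\xi)=\det A+2\xi\qquad(\xi\in\cJ).\]
The factor $2$ is the source of the parity argument in this section.

Let $\mathcal P_0\subset\mathcal P$ be the subspace on which all $v_\alpha$ vanish and $u_\alpha$ vanishes unless $\gamma_0$ is constant. These perturbations involve only commutators, so they depend only on the adjoint connection $\mathrm{ad}\,A$. For $\mathfrak p_0\in\mathcal P_0$, let $\mathcal M$ be the set of gauge classes of solutions of (\ref{eq:ASD}) on all the bundles $V_k$. It is invariant under $\cJ$. Let $\mathcal M^0\subset\mathcal M$ be the subset where $\det A=0$.

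\begin{lem}\label{lem:Dim}
For generic $\mathfrak p_0\in\mathcal P_0$, the set $\mathcal M^0$ is a countable union of smooth manifolds of dimension at most $2\delta$.
\end{lem}
\begin{proof}
Every $A\in\mathcal M^0$ is irreducible, so the holonomy group of $\mathrm{ad}\,A$ does not lie in a circle subgroup of $SO(3)$. Also $\mathrm{ad}\,A$ determines $A$ up to finitely many choices. At each point of $Y$, the trace-free parts of the commutators of holonomies span a subspace of $\mathfrak{su}(V_k)$ which is invariant under the holonomy group. It is nonzero unless the holonomy group of $\mathrm{ad}\,A$ is abelian. There are three cases.

Suppose that the holonomy group acts irreducibly on $\R^3$. Then this subspace is all of $\mathfrak{su}(V_k)$. By the Sard--Smale theorem, these solutions generically form manifolds of dimension $2\delta-8k$.

Suppose that it is a nonabelian subgroup of $O(2)$. Then $\mathrm{ad}\,A$ preserves a nontrivial flat real line subbundle $\lambda$, and the subspace is $\lambda$. There are countably many types of such reductions. For each type, the connections form an affine space over $\Omega^1(\lambda)$, and both sides of (\ref{eq:ASD}) lie in $\Omega^+(\lambda)$. The deformation complex $\Omega^0(\lambda)\to\Omega^1(\lambda)\to\Omega^+(\lambda)$ has index $\frac12(\chi+\sigma)=0$. Applying the Sard--Smale theorem within this affine space shows that these solutions are generically countable.

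In the remaining case the holonomy group is $(\Z/2)^2$. There are finitely many such connections.
\end{proof}

Fix such a $\mathfrak p_0$, with $\|\mathfrak p_0\|<1$. We now map $\mathcal M$ to a finite-dimensional space. For a family of loops $\gamma$ over $B$ and a smooth function $f$ supported in $B$, put
\[W_{\gamma,f}(A)=\int_Bf\,\tr\big(\mathrm{Hol}_\gamma(A)\big).\]
This is a smooth gauge invariant function. It is continuous under Uhlenbeck limits, as in the proof of Lemma~\ref{lem:Compact}. Tensoring with $\xi\in\cJ$ multiplies it by the holonomy of $\xi$ around $\gamma$.

Choose a sequence $W_1,W_2,\dots$ of such functions, using a dense set of families and bump functions on arbitrarily small balls. Then, whenever the holonomy of $A$ around some loop has nonzero trace, there is a $W_i$ with $W_i(A)\ne0$ whose loops are homotopic to that one. Define
\[\Xi(A)=(\det A,W_1(A),\dots,W_m(A))\in\cJ\times\C^m.\]
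This map is $\cJ$--equivariant, where $\xi$ acts by adding $2\xi$ on $\cJ$ and by characters on $\C^m$. Every stabilizer in $\cJ\times\C^m$ lies in the finite group $\cJ[2]$ of elements of order at most two.

\begin{lem}\label{lem:Stab}
If $m$ is large, every point of $\Xi(\mathcal M)$ has stabilizer of order at most $4$.
\end{lem}
\begin{proof}
Otherwise, Lemma~\ref{lem:Compact} gives $A\in\mathcal M$ and a subgroup $G\subset\cJ[2]$ of order $8$ which fixes $W_i(A)$ for every $i$. Let $h$ be the holonomy representation of $A$, on the group of loops at a point. For each $\xi\in G$, the irreducible representations $h$ and $h\otimes\xi$ have the same character, so they are isomorphic. Then the $4$--dimensional representation $\mathrm{End}(h)$ contains $8$ distinct one-dimensional representations, which is impossible.
\end{proof}

Fix such an $m$. Let $\theta_1,\dots,\theta_b$ be a basis of $H^1(\cJ;\Z/2)$, pulled back to $\cJ\times\C^m$.

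\begin{lem}\label{lem:Cup}
If $b\ge6\delta+3$, then the product $\theta_1\cdots\theta_b$ vanishes on an open neighborhood $U$ of $\Xi(\mathcal M)$.
\end{lem}
\begin{proof}
An orbit in $\Xi(\mathcal M)$ is a torus $\cJ/G$, where $G\subset\cJ[2]$ has rank at most two. Up to translation, it projects to $\cJ$ by $\xi\mapsto2\xi$. The image of the induced map on $H_1(\,\cdot\,;\Z/2)$ is isomorphic to $G$. So the restrictions of the $\theta_i$ to the orbit span a space of dimension at most two. The cohomology of a torus is an exterior algebra, so any product of three of the $\theta_i$ vanishes on the orbit. It then vanishes on an invariant tubular neighborhood of the orbit.

The set $\Xi(\mathcal M)$ is compact by Lemma~\ref{lem:Compact}. Its quotient by $\cJ$ is the image of $\mathcal M^0$ in $\C^m/\cJ[2]$. By Lemma~\ref{lem:Dim}, this quotient has Hausdorff dimension at most $2\delta$. So its covering dimension is at most $2\delta$ \cite{HW}. It can therefore be covered by $2\delta+1$ finite families of arbitrarily small closed sets, with the sets in each family pairwise disjoint.

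Thicken these sets slightly and take their preimages in $\cJ\times\C^m$. We obtain open sets $U_0,\dots,U_{2\delta}$ covering $\Xi(\mathcal M)$, each a disjoint union of open subsets of the tubular neighborhoods above. A product of three of the $\theta_i$ vanishes on each $U_j$. By the cup product in relative cohomology, a product of $3(2\delta+1)$ of them vanishes on $U=\bigcup U_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Betti}]
Suppose that $b\ge6\delta+3$, and let $U$ be as in Lemma~\ref{lem:Cup}. Choose $\mathfrak p$ as in Proposition~\ref{prop:Odd} and close to $\mathfrak p_0$. By Lemma~\ref{lem:Compact}, the set $\bigcup_k\Xi(\mathcal N_k)$ is then a compact subset of $U$. Moreover, any limit of $\Xi$ along a divergent sequence in $\mathcal N_0$ lies in $\Xi(\mathcal N_k)$ for some $k>0$.

The closed submanifold $U\cap(\{0\}\times\C^m)$ of $U$ is Poincar\'e dual to $\theta_1\cdots\theta_b=0$. So it bounds a locally finite smooth chain $\Gamma$ with $\Z/2$ coefficients, of codimension $b-1$. Its boundary is already transverse to the maps $\Xi\co\mathcal N_k\to U$, and we put the rest of $\Gamma$ in general position with respect to them.

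For $k>0$ we have $\dim\mathcal N_k\le b-6$, so $\Gamma$ misses $\Xi(\mathcal N_k)$. The preimage of $\Gamma$ in $\mathcal N_0$ is therefore a finite $1$--chain, whose boundary is the fiber of $\det$ over $0$. So this fiber has an even number of points, contradicting Proposition~\ref{prop:Odd}.

Hence $b\le6\delta+2$, and Lemma~\ref{lem:D} gives $b\le6K_\omega\cdot[\omega]+14$.
\end{proof}

\section{Constructing covering spaces}\label{sect:Cover}

The following definition depends only on the homotopy type of $M$.

\begin{defn}\label{defn:Obs}
Let $M$ be a closed $4$--manifold. A class $a\in H^2(M;\Z)$ is {\it obstructed} if there are finite covers $M_i\to M$ of degrees $n_i$, and positive integers $q_i$, such that the pull-back of $a$ takes values in $q_i\Z$ on the toral classes of $M_i$, and
\[\frac{b_1(M_i)}{1+n_i/q_i}\longrightarrow\infty.\]
\end{defn}

If the pull-back of $a$ to some finite cover is obstructed, then so is $a$.

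We begin with knot surgery. Let $X$ be a torus bundle over a closed surface $F$ of positive genus, with fiber $T$. Let $E_K$ be the exterior of a nontrivial knot $K$, and let $N_0$ be the zero surgery on $K$. The manifold $X_K$ is obtained by removing a tubular neighborhood $\nu(T)$ and gluing in $S^1\times E_K$, so that the longitude of $K$ is matched with the meridian of $T$.

\begin{lem}\label{lem:Bundle}
For any $a\in H^2(X;\Z)$ and $l\ge1$, there is a finite cover $X'\to X$ in which the pull-back of $a$ is divisible by $l^2$, and each component of the preimage of $T$ is the cover corresponding to $(l\Z)^2\subset\pi_1(T)$.
\end{lem}
\begin{proof}
By \cite[Proposition~5.5]{Ni}, there is a cover with the second property which is again a torus bundle. In this cover, the reduction of $a$ modulo $l^2$ vanishes on the fiber. Consider the Serre spectral sequence with $\Z/l^2$ coefficients. The image of $a$ in $E^{1,1}$ is a first cohomology class of the base with coefficients in a finite local system, so it dies in a finite cover of the base. After passing to that cover, $a$ is pulled back from the base modulo $l^2$. It then dies in a further cover of the base of degree $l^2$. Covers of the base do not affect the second property.
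\end{proof}

\begin{prop}\label{prop:KnotCover}
If $K$ is not fibered, then every class in $H^2(X_K;\Z)$ is obstructed.
\end{prop}
\begin{proof}
By Gabai \cite{G3}, $N_0$ is not fibered. Let $\widetilde N_0$ be the cover given by Corollary~\ref{cor:Cyclic}, and let $\widetilde E\subset\widetilde N_0$ be the preimage of $E_K$. By \cite[Proposition~5.1]{Ni} and its proof, there is a finite cover $X_1\to X_K$ in which every component of the preimage of $S^1\times E_K$ is the product of a cover of $S^1$ with $\widetilde E$. Let $n_1$ be its degree.

The standard degree one map from $E_K$ to the solid torus gives a homology equivalence $f\co X_K\to X$. So any class in $H^2(X_K;\Z)$ has the form $f^*a$. For a large prime $l>n_1$, take $X'\to X$ from Lemma~\ref{lem:Bundle}, and write its degree as $l^2d$. Let $X_2\to X_K$ be its pull-back under $f$. The preimage of $S^1\times E_K$ in $X_2$ has $d$ components. Each is the product of the $l$--fold cyclic covers of $S^1$ and of $E_K$, and each has connected boundary.

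Let $M'$ be a component of the fiber product of $X_1$ and $X_2$ over $X_K$. Its degree over $X_K$ is $n\le n_1l^2d$, and $f^*a$ is divisible by $q=l^2$ in $M'$.

Over each of the $d$ pieces of $X_2$, choose a component $P$ of its preimage in $M'$. Then $P$ has at most $n_1$ boundary components, each a $3$--torus. Since $l>n_1$ is prime, $P$ is the product of a circle with the preimage of $\widetilde E$ in $(\widetilde N_0)_l$. So $b_1(P)\ge l$ by Corollary~\ref{cor:Cyclic}. Hence the map $H_1(P)\to H_1(P,\partial P)$ has rank at least $l-3n_1$.

The direct sum of these $d$ maps factors through $H_1(M')$. Therefore
\[\frac{b_1(M')}{1+n/q}\ge\frac{d\,(l-3n_1)}{1+n_1d},\]
which tends to infinity with $l$.
\end{proof}

We turn to $S^1\times N$. Say that a closed aspherical $3$--manifold $N$ is in {\it normal form} if one of the following holds.
\begin{itemize}
\item $N$ is a circle bundle over an orientable surface of genus at least two.
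\item Each piece of the JSJ decomposition of $N$ is either hyperbolic or a product $S^1\times B$, where $B$ is an orientable surface with $\chi(B)<0$ and at least two boundary components. This includes closed hyperbolic manifolds.
\end{itemize}
If $\pi_1(N)$ is not virtually solvable, then geometrization implies that $N$ has a finite cover in normal form; see \cite{He,AFW}. Finite covers of a manifold in normal form are again in normal form.

By the {\it Seifert fibers} of $N$ we mean the fiber of the bundle in the first case, and the circle factors of the product pieces in the second. By the JSJ theorem, every subgroup $\Z^2\subset\pi_1(N)$ is conjugate into the group of a JSJ torus, or into the group of a vertical singular torus, that is, a torus swept out by Seifert fibers over a loop in the base.

A class $a\in H^2(S^1\times N;\Z)$ is determined by its K\"unneth components $\phi\in H^1(N;\Z)$ and $\beta\in H^2(N;\Z)$.

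\begin{lem}\label{lem:Toral}
Let $N'\to N$ be a finite cover. Suppose that $\phi$ is divisible by $q$ in $N'$, and that $\beta$ takes values in $q\Z$ on all incompressible tori in $N'$. Then $a$ takes values in $q\Z$ on the toral classes of $S^1\times N'$.
\end{lem}
\begin{proof}
Write a toral class as $[S^1]\times x+y$, with $x\in H_1(N')$ and $y\in H_2(N')$. Then $y$ is toral in $N'$. Gabai \cite{G1} proved that the Thurston norm can be computed with singular surfaces, so $y$ has norm zero. Since $N'$ is irreducible, $y$ is represented by a union of incompressible tori.
\end{proof}

\begin{prop}\label{prop:ProdCover}
Let $N$ be in normal form. The class $a$ is obstructed in each of the following cases.
\begin{enumerate}
\item[(A)] The class $\phi$ vanishes on some Seifert fiber.
\item[(B)] The class $\phi$ is nonzero and not fibered, and it is nonzero on every Seifert fiber and every JSJ torus.
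\end{enumerate}
\end{prop}
\begin{proof}
All our covers will have the form $S^1\times N'$, and we check divisibility using Lemma~\ref{lem:Toral}.

(A) First let $N$ be a circle bundle over $B$. Then $\phi$ is pulled back from $B$. Let $N'$ be induced from the mod $q$ homology cover of $B$, of degree $n\ge q$. Every loop in this cover has class divisible by $q$ in $H_1(B)$. So $\phi$ is divisible by $q$ in $N'$, and so is the value of $\beta$ on any vertical torus. Since $b_1(N')\ge2n$, the ratio in Definition~\ref{defn:Obs} tends to infinity with $q$.

Now suppose that $\phi$ vanishes on the fiber of a JSJ piece $P=S^1\times B$. Let $l$ be a large prime. By Hempel \cite{He}, each hyperbolic piece has a finite regular cover which induces the cover $(l\Z)^2$ on every boundary torus. For a product piece, the mod $l$ homology cover has the same property, because its base has at least two boundary components. Copies of these covers can be glued together to give a finite cover $N''\to N$.

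For a product piece, the image of $H_2$ of the mod $l$ homology cover is divisible by $l^2$. The same is true for the covers of the JSJ tori. So $\beta$ takes values in $l^2\Z$ on the incompressible tori of $N''$ and of all its finite covers. Let $N'\to N''$ be the cover corresponding to the kernel of $\phi$ modulo $l^2$. Then Lemma~\ref{lem:Toral} applies with $q=l^2$. Let $n\ge l^2$ be the degree of $N'\to N$.

Since $\phi$ vanishes on the fiber of $P$, each component of the preimage of $P$ in $N'$ is a product $S^1\times B_j$ whose circle factor covers that of $P$ with degree $l$. Hence
\[\sum_j\chi(B_j)=\frac nl\chi(B)\le-\frac nl,\qquad \sum_j|\partial B_j|\le\frac n{l^2}|\partial B|.\]
The vertical tori over a symplectic system of curves in the $B_j$ are independent in $H_2(N')$, as one sees by intersecting them with the same curves. Therefore
\[b_1(N')\ge\sum_j2g(B_j)\ge\frac nl-\frac n{l^2}|\partial B|.\]
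As $1+n/q\le2n/l^2$, the ratio tends to infinity with $l$.

(B) The hypotheses persist in finite covers. So we may replace $N$ by the cover $\widetilde N$ of Corollary~\ref{cor:Cyclic}. For a large prime $l$, the class $\phi$ is nonzero modulo $l$ on every Seifert fiber and every JSJ torus. Up to homotopy, an incompressible torus in $\widetilde N_l$ covers a JSJ torus or a vertical singular torus in $\widetilde N$. The degree of this covering is divisible by $l$, because $\phi$ vanishes modulo $l$ upstairs but not downstairs. So Lemma~\ref{lem:Toral} applies with $q=l$. The degree of $\widetilde N_l\to\widetilde N$ is also $l$, while $b_1(\widetilde N_l)\ge l$.
\end{proof}

\section{Proofs of the main theorems}\label{sect:Proof}

\begin{lem}\label{lem:NotObs}
Let $(Y,\omega)$ be a closed aspherical symplectic $4$--manifold with $\chi=\sigma=0$. If $[\omega]$ is integral, then it is not obstructed.
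\end{lem}
\begin{proof}
Let $Y'\to Y$ be a cover of degree $n$ in which $[\omega]$ takes values in $q\Z$ on toral classes. It is minimal, since it is aspherical. It also has $\chi=\sigma=0$, so $b_2^+(Y')=b_1(Y')-1$. If $b_1(Y')>2$, apply Theorem~\ref{thm:Betti} to the pull-back of $\omega/q$. This gives
\[b_1(Y')\le6\,\frac nq\,K_\omega\cdot[\omega]+14.\]
So the ratios in Definition~\ref{defn:Obs} are bounded.
\end{proof}

Nondegeneracy is an open condition. Hence a symplectic class can be moved slightly in any direction, and in particular can be made integral after rescaling.

\begin{proof}[Proof of Theorem~\ref{thm:Product}]
If $N$ fibers, then $S^1\times N$ is symplectic by Thurston \cite{Th1}.

Conversely, let $(Y,\omega)$ be homotopy equivalent to $S^1\times N$, with $[\omega]$ integral. Then $Y$ is aspherical and $\chi=\sigma=0$. The K\"unneth component $\phi$ is nonzero because $[\omega]^2\ne0$. Assume that it is not fibered. Then its kernel is not finitely generated, so $\pi_1(N)$ is not virtually polycyclic. For a closed $3$--manifold group, this means that it is not virtually solvable. Passing to finite covers of $N$ and $Y$, we may assume that $N$ is in normal form.

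By Lemma~\ref{lem:NotObs}, neither case of Proposition~\ref{prop:ProdCover} occurs. So $\phi$ is nonzero on every Seifert fiber, but vanishes on some JSJ torus. The pieces adjacent to this torus must be hyperbolic. By Przytycki and Wise \cite{PW}, $\pi_1(N)$ is virtually special, and hence it is virtually residually finite rationally solvable \cite{Agol}. In particular, every nontrivial element has a power which is nonzero in the rational homology of some finite cover.

We apply this twice to each JSJ torus. The first application makes its image in rational homology nonzero, and the second, if needed, removes the remaining kernel. After passing to a common regular cover, we may assume that $H_1(\Sigma;\Q)\to H_1(N;\Q)$ is injective for every JSJ torus $\Sigma$. So the classes in $H^1(N;\R)$ which vanish on a given JSJ torus form a subspace of codimension two.

By Thurston \cite{Th2}, the fibered classes are the rational points of the open cones over certain top-dimensional faces of the norm ball, which is a rational polyhedron. Therefore $\phi$ lies in a closed rational polyhedral cone, of codimension at most one, which contains no fibered class. We can move $\phi$ slightly inside this cone to a rational class which is nonzero on every JSJ torus. It remains nonzero on every Seifert fiber, and it is still the K\"unneth component of a rational symplectic class on $Y$. After rescaling, case (B) of Proposition~\ref{prop:ProdCover} applies. This contradicts Lemma~\ref{lem:NotObs}.
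\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Knot}]
If $K$ is fibered, then $X_K$ is symplectic by \cite{Th1,FS}. Suppose that $K$ is not fibered.

If the base of $X$ is a sphere, then $X=T^2\times S^2$ \cite[Remark~5.2]{Ni}, and $X_K=S^1\times N_0$. By Gabai \cite{G3}, $N_0$ is aspherical and not fibered. So the result follows from Theorem~\ref{thm:Product}.

If the base has positive genus, then $X_K$ is a union of two aspherical pieces along a $\pi_1$--injective $3$--torus, so it is aspherical. It has the same Euler characteristic and signature as $X$, and both are zero \cite{Meyer}. A symplectic manifold homotopy equivalent to $X_K$ would carry an integral symplectic class. This class is obstructed by Proposition~\ref{prop:KnotCover}, contradicting Lemma~\ref{lem:NotObs}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Group}]
In both cases $M$ is a closed aspherical manifold with $\chi(M)=0$. A closed $4$--manifold with the same fundamental group and Euler characteristic as a closed aspherical $4$--manifold is itself aspherical \cite[Chapter~3]{Hi}. It is therefore homotopy equivalent to $M$, and Theorems~\ref{thm:Knot} and \ref{thm:Product} apply.
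\end{proof}

\begin{remark}
The same argument applies to any oriented circle bundle $M$ over a closed hyperbolic $3$--manifold $N$. Let $\phi\in H^1(N)$ be obtained by integrating a rational symplectic class on a manifold homotopy equivalent to $M$ along the fibers. Over any finite cover $N'$, a toral class projects to zero in $H_2(N')$. By the Gysin sequence it is represented by the preimage of a loop, and its area is the value of $\phi$ on that loop. The proof of case (B) then shows that $\phi$ is fibered. For the standard smooth structure, this was proved in \cite{FV2}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, {\it Criteria for virtual fibering}, J. Topol. 1 (2008), 269--284.

\bibitem{AFW} M. Aschenbrenner, S. Friedl, H. Wilton, {\it $3$--manifold groups}, EMS Series of Lectures in Mathematics, 2015.

\bibitem{B} S. Bauer, {\it Almost complex $4$--manifolds with vanishing first Chern class}, J. Differential Geom. 79 (2008), 25--32.

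\bibitem{BMW} B. Booss-Bavnbek, M. Marcolli, B.-L. Wang, {\it Weak UCP and perturbed monopole equations}, Internat. J. Math. 13 (2002), 987--1008.

\bibitem{DK} S. Donaldson, P. Kronheimer, {\it The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem{FL} P. Feehan, T. Leness, {\it PU(2) monopoles. II: Top-level Seiberg--Witten moduli spaces and Witten's conjecture in low degrees}, J. Reine Angew. Math. 538 (2001), 135--212.

\bibitem{FS} R. Fintushel, R. Stern, {\it Knots, links, and $4$--manifolds}, Invent. Math. 134 (1998), 363--400.

\bibitem{FV1} S. Friedl, S. Vidussi, {\it Twisted Alexander polynomials detect fibered $3$--manifolds}, Ann. of Math. 173 (2011), 1587--1643.

\bibitem{FV2} S. Friedl, S. Vidussi, {\it A vanishing theorem for twisted Alexander polynomials with applications to symplectic $4$--manifolds}, J. Eur. Math. Soc. 15 (2013), 2027--2041.

\bibitem{Fr} R. Friedman, {\it Vector bundles and $SO(3)$--invariants for elliptic surfaces}, J. Amer. Math. Soc. 8 (1995), 29--139.

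\bibitem{G1} D. Gabai, {\it Foliations and the topology of $3$--manifolds}, J. Differential Geom. 18 (1983), 445--503.

\bibitem{G3} D. Gabai, {\it Foliations and the topology of $3$--manifolds. III}, J. Differential Geom. 26 (1987), 479--536.

\bibitem{He} J. Hempel, {\it Residual finiteness for $3$--manifolds}, in: Combinatorial group theory and topology, Ann. of Math. Stud. 111 (1987), 379--396.

\bibitem{Hi} J. Hillman, {\it Four-manifolds, geometries and knots}, Geom. Topol. Monogr. 5, 2002.

\bibitem{HW} W. Hurewicz, H. Wallman, {\it Dimension theory}, Princeton University Press, 1941.

\bibitem{Kr} P. Kronheimer, {\it Four-manifold invariants from higher-rank bundles}, J. Differential Geom. 70 (2005), 59--112.

\bibitem{L} T.-J. Li, {\it Quaternionic bundles and Betti numbers of symplectic $4$--manifolds with Kodaira dimension zero}, Int. Math. Res. Not. (2006), Art. ID 37385.

\bibitem{MT} G. Meng, C. Taubes, {\it $\underline{SW}$ = Milnor torsion}, Math. Res. Lett. 3 (1996), 661--674.

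\bibitem{Meyer} W. Meyer, {\it Die Signatur von Fl\"achenb\"undeln}, Math. Ann. 201 (1973), 239--264.

\bibitem{Ni} Y. Ni, {\it Fintushel--Stern knot surgery in torus bundles}, J. Topol. 10 (2017), 164--177; arXiv:1510.07715.

\bibitem{OT} C. Okonek, A. Teleman, {\it Quaternionic monopoles}, Comm. Math. Phys. 180 (1996), 363--388.

\bibitem{PT1} V. Pidstrigach, A. Tyurin, {\it Invariants of the smooth structure of an algebraic surface arising from the Dirac operator}, Russian Acad. Sci. Izv. Math. 40 (1993), 267--351.

\bibitem{PT2} V. Pidstrigach, A. Tyurin, {\it Localisation of the Donaldson's invariants along Seiberg--Witten classes}, arXiv:dg-ga/9507004.

\bibitem{PW} P. Przytycki, D. Wise, {\it Mixed $3$--manifolds are virtually special}, J. Amer. Math. Soc. 31 (2018), 319--347.

\bibitem{RS} D. Ruberman, N. Saveliev, {\it Rohlin's invariant and gauge theory III. Homology $4$--tori}, Geom. Topol. 9 (2005), 2079--2127.

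\bibitem{T1} C. Taubes, {\it The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994), 809--822.

\bibitem{T2} C. Taubes, {\it More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. 2 (1995), 9--13.

\bibitem{T3} C. Taubes, {\it $SW\Rightarrow Gr$: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996), 845--918.

\bibitem{Th1} W. Thurston, {\it Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. 55 (1976), 467--468.

\bibitem{Th2} W. Thurston, {\it A norm for the homology of $3$--manifolds}, Mem. Amer. Math. Soc. 59 (1986), no. 339, 99--130.

\bibitem{U1} K. Uhlenbeck, {\it Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982), 31--42.

\bibitem{U2} K. Uhlenbeck, {\it The Chern classes of Sobolev connections}, Comm. Math. Phys. 101 (1985), 449--457.

\end{thebibliography}

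\end{document}
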